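\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}\def\d{\mathrm d}
\def\Tr{\operatorname{Tr}}\def\tr{\operatorname{tr}}\def\Cov{\operatorname{Cov}}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\wt{\widetilde}\def\wh{\widehat}\def\G{\mathcal G}
\title{The Itzykson--Zuber two-matrix model and its coupled random fields: decoupling and locking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the joint fluctuations of the two spectra in the Hermitian two-matrix model with Itzykson--Zuber interaction, for arbitrary polynomial potentials and any coupling strength. The central theorem concerns a nonsingular point of the spectral curve. Near such a point the eigenvalues of one matrix are, on every scale, asymptotically independent of the eigenvalues of the other matrix in any given window. Coupled local statistics can therefore survive at only finitely many pairs of points. We show that the coupling does survive wherever the two physical sheets of the curve touch. At a double point, in the critical regime, the two spectra lock: after an affine change of variable they agree eigenvalue by eigenvalue. We assume no convexity, no symmetry and nothing about the number of cuts.
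\end{abstract}

\tableofcontents

\section{Introduction}

The Itzykson--Zuber (IZ) two-matrix model is the probability measure
\begin{equation}\label{model}
\frac1{\mathcal Z_n}\,e^{-n\Tr(V(M_1)+W(M_2)-M_1M_2)}\,\d M_1\,\d M_2
\end{equation}
on pairs of $n\times n$ Hermitian matrices. The potentials $V,W$ are real polynomials of even degrees $d_1+1$, $d_2+1$, with positive leading coefficients, and are not both quadratic. Any nonzero coupling constant can be absorbed by rescaling $M_2$. To include double scaling limits, we let the coefficients depend on $n$, provided they converge to those of a pair of the same kind. Limiting formulas refer to the limiting potentials.

The eigenvalues of $M_1$ and $M_2$ form a two-level determinantal point field with four kernels \cite{EM}. Two kernels describe the matrices separately, and two mixed kernels carry the coupling. For the Cauchy interaction with Laguerre weights, Bertola, Gekhtman and Szmigielski \cite{BGS} computed the limits of all four at the origin and found the Meijer-G field, in which the two levels remain coupled; see \cite{BB} for longer chains. They observed \cite[Remark 1.1]{BGS} that nothing comparable was available for the IZ interaction, where one could follow only one of the two spectra.

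The Riemann--Hilbert analysis of \eqref{model} in \cite{DK,Mo,DKM,DG} treats one matrix, for even $V$ and even quartic $W$. The joint local results we know of are of two kinds. The transport method of \cite{FG} applies at weak coupling. When $V$ is quadratic, $M_1$ is a Gaussian perturbation of a multiple of $M_2$, and Claeys, Kuijlaars, Liechty and Wang \cite{CKLW} showed that a singular point can propagate from one spectrum to the other, with the nearby eigenvalues following essentially deterministic trajectories.

We treat arbitrary potentials, with three aims:
\begin{enumerate}
\item to control the mixed kernels on all scales, and to deduce that the spectra decouple outside a finite set of pairs of points;
\item to give a geometric condition under which the coupling survives;
\item to determine the coupled statistics at the simplest points satisfying it.
\end{enumerate}

Our proofs do not require the scaling limits of the individual matrices. They use the differential systems of \cite{BEH,BE}, whose coefficients we bound by counting real zeros. Normal families take the place of steepest descent, as in Lubinsky's work on orthogonal polynomials \cite{Lu}.

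The results are stated in Section \ref{sec:results} and illustrated in Section \ref{sec:appl}. The proofs occupy Sections \ref{sec:prelim}--\ref{sec:lock}. The appendices contain a norm bound and a determinantal identity.

\subsection{Short review of the spectral curve}

We assume that the mean eigenvalue distributions of $M_1,M_2$ converge weakly to probability measures $\mu,\nu$. For fixed potentials of degree at least four this follows from \cite[Theorem 1.1]{Gu}. In general it holds along subsequences, and the limits have compact support (Lemma \ref{norm}). Put
\[
Y(x)=V'(x)-\int\frac{\d\mu(t)}{x-t},\qquad X(y)=W'(y)-\int\frac{\d\nu(t)}{y-t}.
\]
The following is the master loop equation \cite{Ey}. It is usually derived formally (see \cite[Section 3.1]{Du}), so we prove it in Section \ref{sec:loop}.

\begin{proposition}\label{curve}
There is a unique irreducible polynomial $E(x,y)$, monic of degree $d_2+1$ in $y$, with $E(x,Y(x))=E(X(y),y)=0$. The quotient $E(x,y)/\big((x-X(y))(y-Y(x))\big)$ is holomorphic for nonreal $x,y$.
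\end{proposition}

The curve $E=0$ is the \emph{spectral curve}, and the graphs of $Y$ and $X$ are its \emph{physical sheets}. The functions $Y,X$ extend continuously to the closed upper half-plane. At real points we always mean these boundary values. The density of $\mu$ is $\Im Y/\pi$.

\begin{definition}\label{points}
A real $x_0$ is \emph{regular} for $M_1$ if $\nabla E(x_0,Y(x_0))\neq0$, and similarly for $M_2$. Now let $x_0,y_0$ be real, with $Y(x_0)=y_0$ and $X(y_0)=x_0$.
\begin{enumerate}
\item $(x_0,y_0)$ is a \emph{contact point} if some local irreducible branch of the curve at this point contains germs of both physical sheets.
\item $(x_0,y_0)$ is a \emph{double point} if $x_0\in\operatorname{supp}\mu$ and the roots $y_0$ of $E(x_0,\cdot)$ and $x_0$ of $E(\cdot,y_0)$ both have multiplicity exactly two.
\end{enumerate}
\end{definition}

All but finitely many real points are regular. Regular points may be bulk points, square-root edges or cubic cusps.

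At a double point, $Y(x)=y_0+a(x-x_0)+o(|x-x_0|)$ for some $a\neq0$, which we call the \emph{slope}. It is real, because $\Im Y\ge0$ on both sides of $x_0$. On the support, $Y$ and $\overline Y$ are distinct roots with this slope, so the tangent cone is the double line $y-y_0=a(x-x_0)$. Letting $\delta\downarrow0$ in $\Im Y(x_0+i\delta)/\delta$ gives
\begin{equation}\label{slope}
a=V''(x_0)+\int\frac{\d\mu(t)}{(t-x_0)^2}.
\end{equation}

\section{The coupled fields for infinite $n$: decoupling and locking}\label{sec:results}

Let $G_j(z)=\Tr(z-M_j)^{-1}$. A \emph{window} for $M_1$ is a sequence of centres $x_n\in\R$ and scales $\delta_n\ne0$. Its \emph{rescaled spectrum} is the spectrum of $(M_1-x_n)/\delta_n$, and its \emph{fluctuation field} is
\[
\G_1(\zeta)=\delta_n\,(G_1-\E G_1)(x_n+\delta_n\zeta),\qquad \zeta\in\C\setminus\R .
\]
A window $(y_n,\delta_n')$ for $M_2$ defines $\G_2$ in the same way. Scales are positive unless stated otherwise.

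Lemma \ref{apriori} shows that for every window
\begin{equation}\label{var}
\E|\G_j(\zeta)|^2\le\frac1{4|\Im\zeta|^2},
\end{equation}
and that all higher moments are locally bounded. The fields are therefore tight as random holomorphic functions. We call them \emph{asymptotically independent} if every joint subsequential limit is an independent pair.

\begin{theorem}[Decoupling]\label{decouple}
Let $x_0$ be regular for $M_1$, and let $x_n\to x_0$, $\delta_n\to0$. Let $(y_n,\delta'_n)$ be any bounded sequence of centres and scales for $M_2$. Then $\G_1$ and $\G_2$ are asymptotically independent.
\end{theorem}

The second window may be microscopic, mesoscopic or macroscopic, and it may sit at a singular point. By symmetry, two shrinking windows can remain coupled only if neither limit point is regular. This leaves finitely many pairs.

\begin{theorem}[Contact]\label{contact}
Let $(x_0,y_0)$ be a contact point. Every subsequence of $n$ has a further subsequence along which, for suitable $\delta_n,\delta_n'\to0$, the fields of the windows $(x_0,\delta_n)$ and $(y_0,\delta_n')$ converge jointly to a pair that is not independent.
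\end{theorem}

\begin{theorem}[Locking]\label{lock}
Let $(x_0,y_0)$ be a double point with slope $a$. Suppose that $x_n\to x_0$, $\delta_n\to0$, $n\delta_n^2\to\infty$ and
\begin{equation}\label{H}
\frac1n\,\E\Tr|x_n+i\delta_n-M_1|^{-2}\longrightarrow\int\frac{\d\mu(t)}{(t-x_0)^2}.
\end{equation}
Then there are deterministic $y_n\to y_0$ such that the following hold for the windows $(x_n,\delta_n)$ and $(y_n,a\delta_n)$.
\begin{enumerate}
\item[(a)] $\G_1-\G_2\to0$ in probability, locally uniformly on $\C\setminus\R$.
\item[(b)] Fix $N,\eta>0$. With probability tending to one, every subinterval of $[-N,N]$ whose endpoints are at distance at least $\eta$ from both rescaled spectra contains equally many points of each.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{H} always holds if $x_n=x_0$ and $\delta_n\to0$ slowly enough. It also holds at the microscopic scale $\delta_n=n^{-1/(1+\kappa)}$, $\kappa>1$, whenever the mean density at size $n$ is $O(|x-x_n|^\kappa+\delta_n^\kappa)$ near $x_0$. This is the critical regime. The values $\kappa=2$ and $\kappa=5/2$ are those of the Painlev\'e II and Painlev\'e I$^2$ transitions.
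\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Coupled point fields}

\begin{corollary}
In Theorem \ref{decouple}, suppose the rescaled spectra converge separately in law to point fields $\xi,\xi'$. Then they converge jointly to independent copies of $\xi$ and $\xi'$. In Theorem \ref{lock}, suppose both rescaled spectra are tight. Then every joint limit has the form $(\xi,\xi)$.
\end{corollary}

\begin{proof}
The Helffer--Sj\"ostrand formula writes a centred linear statistic, with test function in $C_c^\infty(\R)$, as an integral of $\G_j$ over the plane. By \eqref{var}, a thin strip around $\R$ contributes uniformly little. So these statistics are tight and asymptotically independent. Their centring constants are bounded, because the uncentred statistics are tight too. The second claim follows from (b).
\end{proof}

Thus, if one of the two points is regular and the marginal limits exist, joint gap probabilities on bounded intervals factorize in the limit. At a double point they reduce to gap probabilities of a single field. The Meijer-G field of \cite{BGS} has neither property.

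\subsection{A family with all three behaviours}

Take $V(x)=x^2/(2\theta)$ and $W(y)=y^4/4-y^2+\theta y^2/2$ with $\theta>0$. Then $M_2$ follows the critical quartic one-matrix model, and $\d\nu=\frac1{2\pi}y^2\sqrt{4-y^2}\,\d y$. The matrix $M_1/\theta$ is $M_2$ plus an independent GUE matrix of variance $1/\theta$. The spectral curve is
\[
s^2-sy^3+y^4=0,\qquad s=x-(\theta-1)y .
\]
Since $\int y^{-2}\d\nu=1$, the density of $\mu$ at $0$ is positive exactly when $\theta<1$ \cite{Bi}. Over $x=0$ the curve reads $y^2\big((\theta-1)^2+\theta y^2\big)=0$. There are three cases.
\begin{itemize}
\item For $\theta<1$ the origin is regular for $M_1$, and the spectra decouple there.
\item For $\theta>1$ the origin is a double point with slope $1/(\theta-1)$. This is the situation of \cite{CKLW}, which Theorem \ref{lock} extends to arbitrary $V$.
\item The value $\theta=1$ is the Duits--Geudens point \cite{DG}, cited in \cite{BGS} as a case where only one spectrum could be analysed. The two local branches $x\approx\pm iy^2$ both carry a germ of the graph of $X$. So this is a contact point, and the spectra stay coupled.
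\end{itemize}

\subsection{Outlook}

Two questions remain open. At contact points that are not double points, Theorem \ref{contact} gives dependence on slowly shrinking scales, but does not identify the microscopic two-level field. We also do not treat pairs of nonregular points that are not contact points.

\section{From characteristic polynomials to the spectral curve; preliminaries}\label{sec:prelim}

We write $\hbar=1/n$, $\tr=\hbar\Tr$, and $\C_+$ for the upper half-plane. Covariances are bilinear, and constants do not depend on $n$. A tilde marks the object obtained by exchanging the two matrices.

\subsection{The four kernels}

Put $\omega(x,y)=e^{-n(V(x)+W(y)-xy)}$ and $\langle p|q\rangle=\iint p(x)q(y)\,\omega\,\d x\,\d y$. There are unique monic polynomials $\pi_k,\sigma_k$ of degree $k$ with $\langle\pi_j|\sigma_k\rangle=h_k\delta_{jk}$, and $h_k>0$ \cite{EMc}. Define
\[
\phi_k(x)=\frac1{h_k}\int\sigma_k(y)\omega(x,y)\,\d y,\qquad c_k(w)=\int\frac{\phi_k(x)}{w-x}\,\d x,
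\]
and
\begin{align*}
B(z,w)&=1+(z-w)\sum_{k<n}\pi_k(z)c_k(w),\qquad K(z,z')=\sum_{k<n}\frac{\pi_k(z)\sigma_k(z')}{h_k},\\
L(w,w')&=\Big\langle\frac1{w-x}\Big|\frac1{w'-y}\Big\rangle-\sum_{k<n}h_kc_k(w)\wt c_k(w').
\end{align*}
Up to Cauchy transforms and elementary terms, $B,\wt B,K,L$ are the four kernels of \cite{EM}; the mixed ones are $K$ and $L$.

Let $R(z,w)=\det(z-M_1)/\det(w-M_1)$. The next identity is of a known type \cite{AP,Be,De}. We prove it in Appendix \ref{app:ratio}. For distinct nonreal arguments,
\begin{equation}\label{ratio}
\E\prod_{a}R(z_a,w_a)\prod_{d}\wt R(z_d',w_d')=
\frac{\det\begin{pmatrix}\dfrac{B(z_a,w_b)}{w_b-z_a}&L(w_b,w'_c)\\[10pt]-K(z_a,z'_d)&\dfrac{\wt B(z'_d,w'_c)}{w'_c-z'_d}\end{pmatrix}}
{\det\Big[\dfrac1{w_b-z_a}\Big]\det\Big[\dfrac1{w'_c-z'_d}\Big]},
\end{equation}
with rows indexed by $b,d$ and columns by $a,c$. In particular $\E R=B$ and
\begin{equation}\label{KL}
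\Cov\big(R(z,w),\wt R(z',w')\big)=(w-z)(w'-z')K(z,z')L(w,w').
\end{equation}
Letting $w\to z$ and $w'\to z'$ gives $\Cov(G_1(z),G_2(z'))=K(z,z')L(z,z')$.

Put $\Lambda_j(z)=\E\Tr\log(z-M_j)$ on $\C\setminus\R$.

\begin{lemma}\label{apriori}
The bound \eqref{var} holds, and all moments of $\G_j$ are locally bounded. If $z,w\in\C_+$ are at hyperbolic distance at most $\rho$, then
\begin{equation}\label{expmom}
\E|R(z,w)|^2\le C_\rho|B(z,w)|^2\le C'_\rho\,e^{2\Re(\Lambda_1(z)-\Lambda_1(w))}.
\end{equation}
The outer terms are unchanged if $z$ or $w$ is conjugated.
\end{lemma}

\begin{proof}
Apply \eqref{ratio} to $R(z,w)R(\bar z,\bar w)$. The numerator is
\[
\frac{|B(z,w)|^2}{|w-z|^2}-\frac{|B(z,\bar w)|^2}{|\bar w-z|^2}.
\]
Dropping the negative term gives
\[
\E|R(z,w)|^2\le|B(z,w)|^2\Big(1+\frac{|z-w|^2}{4\Im z\,\Im w}\Big).
\]
This is the first inequality in \eqref{expmom}, and its limit as $z\to w$ is \eqref{var}.

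By the Paley--Zygmund inequality, $|R|\ge|B|/2$ with probability at least $c_\rho>0$. By \eqref{var}, the variable
\[
S=\log|R(z,w)|-\Re(\Lambda_1(z)-\Lambda_1(w))=\Re\int_w^z(G_1-\E G_1)
\]
has $L^2$ norm at most $\rho/2$. Hence, for large $C$, the events $|R|\ge|B|/2$ and $S\le C$ intersect. This gives the second inequality.

Exchanging $z$ and $w$, we get $\E e^{2|S|}\le C$. As $S$ is harmonic in $z$, the gradient estimate bounds all moments of $\G_1$.
\end{proof}

\subsection{A criterion for independence}

For two windows write $z=x_n+\delta_n\zeta$ and $z'=y_n+\delta_n'\zeta'$. Let $z^\pm$ stand for $z$ or $\bar z$.

\begin{lemma}\label{criterion}
Suppose that, for $(\zeta,\zeta')$ in a nonempty open subset of $\C_+^2$,
\[
\delta_n\delta_n'\,\max_{\pm,\pm}|K(z^\pm,z'^\pm)|\,\max_{\pm,\pm}|L(z^\pm,z'^\pm)|\to0 .
\]
Then $\G_1$ and $\G_2$ are asymptotically independent.
\end{lemma}

\begin{proof}
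Rescale $w,w'$ in the same way as $z,z'$, and consider
\[
\Psi_n=\delta_n\delta'_n\,K(z,z')L(w,w')\,e^{\Lambda_1(w)-\Lambda_1(z)+\Lambda_2(w')-\Lambda_2(z')}.
\]
By \eqref{KL}, \eqref{expmom} and the maximum principle, $\Psi_n$ is locally bounded on $(\C\setminus\R)^4$ in the rescaled variables. Any limit is a product $k\cdot l$, with $k$ holomorphic in the first pair of variables and $l$ in the second. By hypothesis $k(\zeta^\pm,\zeta'^\pm)\,l(\zeta^\pm,\zeta'^\pm)=0$ on an open set, for all sixteen choices of signs. The identity theorem gives $\Psi_n\to0$ on every component.

Now put $U_1(\zeta)=R(z,\bar z)e^{\Lambda_1(\bar z)-\Lambda_1(z)}$ and define $U_2$ likewise. Then
\[
|U_j|=1,\qquad U_j(\bar\zeta)=U_j(\zeta)^{-1},\qquad \partial_\zeta\log U_j=\G_j .
\]
So the $U_j$ are tight, together with their derivatives.

Apply \eqref{ratio} to $\prod_aU_1(\zeta_a)\prod_dU_2(\zeta'_d)$ at generic points. Absorb the exponentials and the scales into the rows and columns. The diagonal blocks are then bounded, by \eqref{expmom}. Each term of the determinant that uses the off-diagonal blocks contains equally many entries of both. It therefore contains a factor $\Psi_n$ and tends to zero.

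So the expectation factorizes in any joint limit, first at generic points and then, by continuity, at all points. Trigonometric moments determine laws on a torus. Hence the limits of $U_1,U_2$ are independent, and so are their logarithmic derivatives.
\end{proof}

\subsection{Loop equations}\label{sec:loop}

Put $A_1=(x-M_1)^{-1}$, $A_2=(y-M_2)^{-1}$ and
\[
\wh Y(x)=V'(x)-\tr A_1,\qquad \wh X(y)=W'(y)-\tr A_2,\qquad u=1-\tr A_1A_2 .
\]
Direct algebra gives
\begin{equation}\label{loop}
(y-\wh Y(x))\,u=\Xi_1+e_1,\qquad (x-\wh X(y))\,u=\Xi_2+e_2,
\end{equation}
where
\begin{align*}
\Xi_1&=y-V'(x)+\tr\frac{V'(x)-V'(M_1)}{x-M_1}A_2,\\
e_1&=\tr\big((V'(M_1)-M_2)A_1A_2\big)-\tr A_1\,\tr A_1A_2,
\end{align*}
and $\Xi_2=\wt\Xi_1$, $e_2=\wt e_1$. Note that $\Xi_1$ is a polynomial in $x$. Likewise $\Xi_2$ is a polynomial in $y$, with leading term $-w_0y^{d_2}$, where $w_0$ is the leading coefficient of $W'$.

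For a density $e^{-U}$ and a real vector field $k$, integration by parts shows that $\nabla U\cdot k-\operatorname{div}k$ has mean zero and second moment $\E[\operatorname{Hess}U(k,k)+\Tr(Dk)^2]$. Apply this in the variable $M_1$ to the Hermitian and anti-Hermitian parts of $A_1A_2$, whose derivative is $H\mapsto A_1HA_1A_2$. For nonreal $x,y$ we obtain $\E e_j=0$ and
\begin{equation}\label{noise}
\E|e_j|^2\le C\hbar^2\,\E\Big[\big(1+\|M_j\|^{d_j}+\tr|A_j|^2\big)\tr\big(|A_1|^2|A_2|^2\big)\Big].
\end{equation}

\begin{proof}[Proof of Proposition \ref{curve}]
Let $u_\infty$ be a subsequential limit of $\E u$ on $(\C\setminus\R)^2$. Take expectations in \eqref{loop}, and use \eqref{var} and Lemma \ref{norm}. This shows that $(y-Y)u_\infty$ is a polynomial in $x$ and $(x-X)u_\infty$ is a polynomial in $y$. Hence
\[
E=-w_0^{-1}(x-X(y))(y-Y(x))\,u_\infty
\]
is a polynomial in both variables. It is monic of degree $d_2+1$ in $y$ and vanishes on both graphs.

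For large $x$ its roots are $Y(x)$, of order $|x|^{d_1}$, and the $d_2$ large solutions of $X(y)=x$, of order $|x|^{1/d_2}$. These orders differ because $d_1d_2>1$. The latter roots are permuted cyclically around $x=\infty$. If $E$ were reducible, $y-Y(x)$ would be a factor and $Y$ a polynomial. This is impossible, since $Y-V'\sim-1/x$. Uniqueness follows from irreducibility.
\end{proof}

\begin{lemma}\label{nonres}
If $x_0$ is regular for $M_1$ and $y_0$ is real, then $X(y_0)\ne x_0$ or $Y(x_0)\ne y_0$.
\end{lemma}

\begin{proof}
Otherwise $(x_0,y_0)$ is a nonsingular point, say with $\partial_yE\neq0$; the other case is symmetric. Near this point the curve is a graph over $x$, and it is the graph of $Y$ for nonreal $x$. It also contains the points $(X(y),y)$. Hence $x-X(y)$ and $y-Y(x)$ both vanish on an open piece of the curve where $x,y$ are nonreal. Since $E$ has a simple zero there, the quotient in Proposition \ref{curve} has a pole, a contradiction.
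\end{proof}

\section{Biorthogonal polynomials and their mixed kernels}\label{sec:bops}

\subsection{Zeros and recurrences}

Let $r\not\equiv0$ be real, continuous and decaying faster than exponentially. We use two facts.
\begin{enumerate}
\item[(Z1)] If $r$ is orthogonal to the polynomials of degree less than $m$, and its Cauchy transform vanishes at $l\ge0$ distinct points $w_i\in\C_+$, then $r$ has at least $m+2l$ sign changes.
\item[(Z2)] The Laplace transform of $r$ has at most as many real zeros as $r$ has sign changes.
\end{enumerate}
For (Z1), note that $r(x)/\prod|x-w_i|^2$ is orthogonal to the polynomials of degree less than $m+2l$. Fact (Z2) is Descartes' rule \cite[Part V]{PS}.

For the polynomials, the next lemma is the interlacing property of \cite{DGK}.

\begin{lemma}\label{herglotz}
The functions $\pi_{k-1}/\pi_k$, $c_k/c_{k-1}$ and $c_0$ are Stieltjes transforms of probability measures. In particular, their logarithmic derivatives are bounded by $1/|\Im z|$.
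\end{lemma}

\begin{proof}
Let $p$ be a nonzero real combination of $\pi_k$ and $\pi_{k-1}$. The function $\int p(x)\omega(x,y)\,\d x$ is orthogonal to the polynomials of degree less than $k-1$. By (Z1) and (Z2), $p$ has at least $k-1$ sign changes, and hence no nonreal zero.

A nonzero real combination of $\phi_k$ and $\phi_{k-1}$ has the same orthogonality, and at most $k$ real zeros by (Z2). By (Z1), its Cauchy transform has no zero in $\C_+$.

So both ratios omit all real values on $\C_+$, and both are asymptotic to $1/z$ at $i\infty$. This proves the claim for them. Finally, $\phi_0$ is a probability density.
\end{proof}

Define
\[
Q_{kj}=\langle x\pi_k|\sigma_j\rangle/h_j,\qquad P_{kj}=\langle\pi_k|y\sigma_j\rangle/h_j,\qquad \Delta=V'(Q)-P .
\]
Integration by parts gives the following relations \cite{BEH}, for the column vectors $\pi=(\pi_k)$ and $c=(c_k)$:
\[
Q\pi=z\pi,\quad \hbar\pi'=\Delta\pi,\quad (Q^Tc)_j=zc_j-\delta_{j0},\quad \hbar c'=-\Delta^Tc,\quad [Q,\Delta]=\hbar .
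\]
The matrix $Q$ has one superdiagonal, equal to $1$, and $d_2$ subdiagonals. The matrix $P$ has $d_1$ superdiagonals and one subdiagonal, $P_{k,k-1}=\gamma_k:=h_k/h_{k-1}$. The matrix $\Delta$ is strictly lower triangular, with $\Delta_{k,k-1}=k\hbar$, and $W'(P)-Q$ is strictly upper triangular.

\begin{lemma}\label{bounded}
In the rows $k\le3n/2$ the entries of $Q$ and $P$ are bounded. For $n/2\le k\le 3n/2$, the numbers $\gamma_k$ and $Q_{k,k-d_2}$ are bounded below by a positive constant.
\end{lemma}

\begin{proof}
The zeros of $\pi_k$, $k\le2n$, lie in a fixed interval $[-R_1,R_1]$, by Lemmas \ref{norm} and \ref{herglotz}. So on $|z|=2R_1$ the ratios $\pi_{k-1}/\pi_k$ are bounded above and below. As in \cite{AKLR}, note that $Q_{k,k-j}$ is the value at infinity of
\[
\Big(z\pi_k-\pi_{k+1}-\sum_{0\le i<j}Q_{k,k-i}\pi_{k-i}\Big)\Big/\pi_{k-j}.
\]
The maximum principle and induction on $j$ bound the entries of $Q$. The entries of $P$ are those of $V'(Q)$, except for $\gamma_k=V'(Q)_{k,k-1}-k\hbar$. So they are bounded too.

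If $i\ge k>j$, every term of $Q_{ij}=W'(P)_{ij}$ contains the factor $\gamma_k$. Every term of $V'(Q)_{k,k-1}$ contains such an entry $Q_{ij}$. Hence $k\hbar\le C\gamma_k$. Finally, $Q_{k,k-d_2}=w_0\gamma_k\cdots\gamma_{k-d_2+1}$.
\end{proof}

\subsection{The differential system}

Let $\chi$ be the projection onto the indices $k<n$. For a sequence $v$, write $\underline v=(v_{n-d_2},\dots,v_n)^T$. Define $f(z)=\underline\pi(z)$, and define $g(w)\in\C^{d_2+1}$ by
\[
g(w)^T\underline v=c(w)^T[\chi,Q]\,v\qquad\text{for all }v .
\]
By Lemma \ref{bounded}, $g$ is obtained from $(c_{n-1},\dots,c_{n+d_2-1})$ by a matrix that is bounded and has a bounded inverse. The recurrences give
\[
B(z,w)=g(w)^Tf(z).
\]
For bounded $z$ and bounded $|k-n|$, they also give $|\pi_k|\le C|f|$ and $|c_k|\le C|g|$.

A solution of $Qv=zv$ near the index $n$ is determined by $\underline v$. Define the matrix $D_n(z)$ by $D_n(z)\underline v=\underline{Pv}$ for such solutions. It is a polynomial in $z$, with bounded degree and bounded coefficients. We have the dual systems of \cite{BEH}:
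\begin{equation}\label{ODE}
\hbar f'=(V'-D_n)f,\qquad \hbar g'=-(V'-D_n)^Tg .
\end{equation}

The first system is clear. For the second, let $\underline v(z)$ be any solution of the first, and extend it by $Qv=zv$. Since $[Q,\Delta]=\hbar$, the sequence $\hbar v'-\Delta v$ solves the same recurrence, with zero initial data. So it vanishes. By the Jacobi identity,
\[
\hbar(g^T\underline v)'=c^T[[\chi,Q],\Delta]v=c^T[[\chi,\Delta],Q]v=0 .
\]
As $\underline v$ was arbitrary, the second system follows.

Put $E_n(x,y)=\det(y-D_n(x))$ and $\Pi_n=fg^T$, so that $\Tr\Pi_n=1$ and $\|\Pi_n\|=|f||g|$. Define
\[
\overline Y_n=V'-\hbar\,\E G_1,\qquad Y_n=V'-\hbar\pi_n'/\pi_n,\qquad Y_n^*=V'+\hbar c_n'/c_n .
\]
Here the bar in $\overline Y_n=\E\wh Y$ denotes the mean. Since $\E G_1(z)=\partial_zB(z,w)|_{w=z}$, we have $\overline Y_n=\Tr D_n\Pi_n$. By \eqref{ODE} and Lemma \ref{herglotz},
\begin{equation}\label{approx}
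|(D_n-Y_n)f|\le\frac{C\hbar}{|\Im z|}|f|,\qquad |(D_n^T-Y_n^*)g|\le\frac{C\hbar}{|\Im z|}|g| .
\end{equation}

\begin{proposition}\label{local}
Let $z$ range over a bounded set.
\begin{enumerate}
\item[(i)] $\|\Pi_n(z)\|\le C/|\Im z|$.
\item[(ii)] $E_n\to E$, and $E_n(z,\overline Y_n(z))=O(\hbar/|\Im z|)$ for $|\Im z|\ge\hbar$.
\item[(iii)] If $z_n\in\C_+$, $z_n\to x_0$ and $n\Im z_n\to\infty$, then $\overline Y_n(z_n)$, $Y_n(z_n)$ and $Y^*_n(z_n)$ tend to $Y(x_0)$.
\item[(iv)] If $z_n\in\C_+$ tends to a regular point $x_0$, then $\Im z_n\,\|\Pi_n(z_n)\|\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take the two ratios $R(\alpha,\beta)$ and $R(z,w)$ in \eqref{ratio}, and let $w\to z$. This gives
\[
\Cov(R(\alpha,\beta),G_1(z))=\frac{\beta-\alpha}{(z-\alpha)(\beta-z)}\Big(g(\beta)^T\Pi_n(z)f(\alpha)-B(\alpha,\beta)\Big).
\]
Let $\alpha,\beta$ range over two fixed disjoint closed discs in $\C_+$. By Lemma \ref{apriori} and $|B(\alpha,\beta)|\le|g(\beta)||f(\alpha)|$,
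\[
|g(\beta)^T\Pi_n(z)f(\alpha)|\le C|g(\beta)||f(\alpha)|/|\Im z| .
\]
The recurrences and Lemma \ref{herglotz} show that, for $k$ near $n$ and $\Im z\ge1$, both $\pi_k/\pi_{k-1}$ and $c_{k-1}/c_k$ equal $z+O(1)$. So the components of any subsequential limit of $f/\pi_n$ are linearly independent holomorphic functions. The same holds for $g/c_{n-1}$. Their values at finitely many points $\alpha$ and $\beta$ therefore form bases, and (i) follows.

(ii) Let $\delta=|\Im z|\ge\hbar$. By \eqref{ODE} and (i),
\[
g^TD_n^jf=(V'(z)-\hbar\partial_z)^jB(z,w)\big|_{w=z}+O(\hbar/\delta).
\]
By \eqref{expmom}, $B(z,w)e^{\Lambda_1(w)-\Lambda_1(z)}$ is bounded for $|z-w|\le\delta/2$, and it equals $1$ at $z=w$. Also, $V'-\overline Y_n$ is a Stieltjes transform, so the $i$th derivative of $\overline Y_n$ is $O((1+|\overline Y_n|)\delta^{-i})$. Hence, for $j\ge1$,
\[
g^TD_n^jf=\overline Y_n^{\,j}+O\big((\hbar/\delta)(1+|\overline Y_n|)^{j-1}\big).
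\]
By the Cayley--Hamilton theorem, $\overline Y_n$ is bounded and $E_n(z,\overline Y_n)=O(\hbar/\delta)$. So every limit of $E_n$ vanishes on the graph of $Y$. It is monic of degree $d_2+1$ in $y$, and therefore equals $E$.

(iii) By \eqref{approx}, $Y_n$ and $Y_n^*$ satisfy the estimate in (ii) as well. By Lemma \ref{herglotz}, they differ from $V'$ by $O(1/\Im z)$. Their limits on $\C_+$ are thus holomorphic roots of $E$ that are close to $V'$ near $i\infty$. The only such root is $Y$. This settles the case $x_0\in\C_+$.

For real $x_0$, join $z_n$ to $\Re z_n+i\varepsilon$ by a vertical segment, with $\varepsilon$ small and fixed. Along it, each of the three functions stays close to the finite set of roots of $E(x_0,\cdot)$. At the top it is close to $Y(x_0)$. By continuity it is close to $Y(x_0)$ at $z_n$.

(iv) Put $y_0=Y(x_0)$ and $\delta_n=\Im z_n$. Pass to a subsequence with $D_n\to D$, and put $D_0=D(x_0)$.

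Suppose first that $n\delta_n\to\infty$ and $\delta_n\Pi_n(z_n)\to N_0\neq0$. By \eqref{approx} and (iii), $N_0$ is the product of a right and a left eigenvector of $D_0$ for $y_0$. Since $\Tr N_0=0$, this eigenvalue is not simple. Regularity then gives $\partial_xE(x_0,y_0)\ne0$. So the adjugate of $y_0-D_0$ is a nonzero multiple of $N_0$, and Jacobi's formula gives $\Tr D'(x_0)N_0\ne0$.

On the other hand, \eqref{ODE} gives $\Tr D_n\Pi_n'=0$, so $\Tr D_n'\Pi_n=\overline Y_n{}'$. By (iii) and Cauchy's estimate, $\delta_n\overline Y_n{}'(z_n)\to0$. This is a contradiction.

Suppose next that $\delta_n=O(\hbar)$. Evaluate $f/|f(z_n)|$ and $g/|g(z_n)|$ at $z_n+it\hbar$. By \eqref{ODE}, along a subsequence and up to unimodular factors, they converge to $e^{-itD_0}f_*$ and $e^{itD_0^T}g_*$, with $f_*,g_*\ne0$. By \eqref{approx} and (iii), their directions approach the eigenspaces for $y_0$ as $t\to\infty$. So $f_*$ and $g_*$ have nonzero components in the corresponding generalized eigenspaces. For large $t$, the norms of the two limits are therefore at least $ce^{t\Im y_0}$ and $ce^{-t\Im y_0}$. Now (i), applied at $z_n+it\hbar$, gives $\limsup\hbar\|\Pi_n(z_n)\|\le C/t$. Let $t\to\infty$.
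\end{proof}

\subsection{The mixed kernels}

Put $\mathsf s=(\sigma_k/h_k)$ and $\mathsf r=(h_k\wt c_k)$. Integration by parts gives $Q^T\mathsf s=(W'-\hbar\partial)\mathsf s$. Also $L(z,\cdot)$ is the Cauchy transform of
\[
\ell_z(y)=\int\frac{B(x,z)}{z-x}\,\omega(x,y)\,\d x .
\]
This function is orthogonal to the polynomials of degree less than $n$, and $(z-W'-\hbar\partial_y)\ell_z=\int B(x,z)\,\omega\,\d x$. We obtain the Christoffel--Darboux relations (compare \cite{BE})
\begin{equation}\label{CD}
\begin{aligned}
(z-W'(z')+\hbar\partial_{z'})K(z,z')&=\mathsf s(z')^T[\chi,Q]\,\pi(z),\\
(z-W'(z')-\hbar\partial_{z'})L(z,z')&=c(z)^T[\chi,Q]\,\mathsf r(z').
\end{aligned}
\end{equation}
The key step is to exclude large solutions of the homogeneous equations.

\begin{proposition}\label{mixed}
Let $z=z_n$ be nonreal and $z'=z_n'\in\C_+$, with $z_n\to x_0$ and $z_n'\to y_0$. The limits may be real. If $X(y_0)\notin\{x_0,\bar x_0\}$, then
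\begin{equation}\label{mixedbound}
|K(z,z')|\le C\,|f(z)||\wt f(z')|/h_n,\qquad |L(z,z')|\le C\,h_n|g(z)||\wt g(z')| .
\end{equation}
\end{proposition}

\begin{proof}
The right sides of \eqref{CD} obey these bounds, by Lemma \ref{bounded}. Suppose the bound on $K$ fails. Put $m_n=\max_\pm|K(z^\pm,z')|$. Along a subsequence,
\[
m_nh_n/(|f(z)||\wt f(z')|)\to\infty .
\]
By \eqref{ODE}, \eqref{CD} and Gronwall's inequality, this persists when $z'$ is replaced by $z'+iT_n\hbar$ with $T_n\to\infty$ slowly. So we may assume $n\Im z'\to\infty$.

By \eqref{CD}, along a further subsequence and locally uniformly in $\zeta\in\C$,
\[
K(z^\pm,z'+\hbar\zeta)/m_n\to\alpha_\pm e^{(W'(y_0)-x_0^\pm)\zeta},\qquad \max|\alpha_\pm|=1 .
\]
By Proposition \ref{local}(iii) for the second matrix,
\[
\sigma_n(z'+\hbar\zeta)/\sigma_n(z')\to e^{(W'(y_0)-X(y_0))\zeta}.
\]
Consider the two real polynomials $K(z,\cdot)+K(\bar z,\cdot)$ and $iK(z,\cdot)-iK(\bar z,\cdot)$. For one of them, call it $q$, a positive multiple of $(q/\sigma_n)(z'+\hbar\zeta)$ converges to a nonzero combination of $e^{(X(y_0)-x_0)\zeta}$ and $e^{(X(y_0)-\bar x_0)\zeta}$. This limit is a transcendental entire function, so it takes some positive value at two points. By Hurwitz's theorem, for large $n$ there is $t>0$ such that $q-t\sigma_n$ has two distinct zeros in $\C_+$.

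However, $\langle p|K(z,\cdot)\rangle=p(z)$ whenever $\deg p<n$. Hence
\[
|z-x|^2\int(q-t\sigma_n)(y)\,\omega(x,y)\,\d y
\]
is orthogonal to the polynomials in $x$ of degree less than $n-2$. By (Z1) and (Z2), the real polynomial $q-t\sigma_n$ of degree $n$ has at least $n-2$ real zeros. So it has at most one zero in $\C_+$, a contradiction.

For $L$ we argue in the same way, with $\wt c_n$ in place of $\sigma_n$ and opposite exponents. We find a real combination $\ell$ of $\Re\ell_z$ and $\Im\ell_z$, and $t>0$, such that the Cauchy transform of $\ell-t\wt\phi_n$ has two distinct zeros in $\C_+$. This function is orthogonal to the polynomials of degree less than $n$. So by (Z1) it has at least $n+4$ sign changes. But it equals $\int p(x)|z-x|^{-2}\omega(x,y)\,\d x$ for a real polynomial $p$ of degree $n+2$, which contradicts (Z2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{decouple}]
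We may assume that $y_n\to y_0$ and $\delta_n'\to\delta'\ge0$.

If $\delta'>0$, take $\zeta'$ in an open set where $X(y_0+\delta'\zeta')\neq x_0$, and apply Proposition \ref{mixed}. If $\delta'=0$, Lemma \ref{nonres} shows that either Proposition \ref{mixed} applies, or its version with the two matrices exchanged does.

In both cases \eqref{mixedbound} holds. By conjugation it holds at all four points $(z^\pm,z'^\pm)$. The quantity in Lemma \ref{criterion} is thus at most
\[
C\cdot\delta_n\|\Pi_n(z)\|\cdot\delta_n'\|\wt\Pi_n(z')\| .
\]
The first factor tends to zero by Proposition \ref{local}(iv). The second is bounded by Proposition \ref{local}(i).
\end{proof}

\subsection{Contact points}

\begin{proof}[Proof of Theorem \ref{contact}]
Pass to a subsequence along which all entries of $Q$ and $P$ at fixed distance from the position $(n,n)$ converge. The limits, again denoted $Q,P$, commute, and $D_n\to D$. For a generic point $p=(x,y)$ of the curve, let $\Pi(p)$ be the spectral projector of $D(x)$ for the eigenvalue $y$. It is a rational function on the curve.

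Fix generic nonreal $z,z'$, and put $p=(z,Y(z))$ and $q=(X(z'),z')$. By \eqref{approx}, $\Pi_n(z)\to\Pi(p)$. By Propositions \ref{local}(i) and \ref{mixed}, the functions $h_nK/(\pi_n\sigma_n)$ and $\pi_n\sigma_nL/h_n$ are bounded near $(z,z')$. So the operator $\hbar\partial_{z'}$ applied to them tends to zero, and \eqref{CD} gives
\[
K(z,z')L(z,z')=\frac{\big(\mathsf s^T[\chi,Q]\pi\big)\big(c^T[\chi,Q]\mathsf r\big)}{(z-X(z'))^2}+o(1).
\]

Divide $\mathsf s$ by its $n$th component, and multiply $\mathsf r$ by the same number. Along a subsequence they converge to a left and a right joint eigenvector $s(z')$, $r(z')$ of $Q$ and $P$, with eigenvalues $X(z')$ and $z'$. The identity $\wt B(z',z')=1$ becomes $s^T[\chi,P]r=-1$.

Since $Q$ and $P$ commute, $[[\chi,Q],P]=[[\chi,P],Q]$. Evaluating this between $s(z')$ and $r(z'')$ gives
\[
(z''-z')\,s^T[\chi,Q]r=(X(z'')-X(z'))\,s^T[\chi,P]r .
\]
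So $s^T[\chi,Q]r=-X'(z')$ at $z''=z'$. The same commutator identity shows that the functional $s^T[\chi,Q]$ is a left eigenvector of $D(X(z'))$ with eigenvalue $z'$, while $\underline r$ is a right one. Therefore
\begin{equation}\label{Omega}
\Cov(G_1(z),G_2(z'))\,\d z\,\d z'\to-\Omega(p,q),\qquad
\Omega=\Tr\big(\Pi(p)\Pi(q)\big)\frac{\d x_p\,\d x_q}{(x_p-x_q)^2}.
\end{equation}
By \eqref{var} and Vitali's theorem, this holds for all nonreal $z,z'$.

Let $t$ be a local parameter on the common branch, so that $x-x_0\sim c_1t^{m_1}$ and $y-y_0\sim c_2t^{m_2}$. For distinct sheets, $\Tr\Pi(p)\Pi(q)$ vanishes to second order on $x_p=x_q$. So the only poles of $\Omega$ near $(0,0)$ lie on $t=0$, $t'=0$ and $t=t'$. On the diagonal $\Tr\Pi^2=1$. Thus, for some $m$,
\[
\Omega=\frac{H(t,t')}{(tt')^m(t-t')^2}\,\d t\,\d t',\qquad H\text{ holomorphic},\quad H(t,t)=t^{2m}.
\]
In particular $H$ vanishes at the origin to order at most $2m$. For generic $T,T'$, the coefficient of $\Omega$ at $(\varepsilon T,\varepsilon T')$ therefore has modulus at least $c\varepsilon^{-2}$ when $\varepsilon$ is small.

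Each physical sheet contains an open sector of the $t$-plane. Choose $T,T'$ in these sectors, with $c_1T^{m_1}$ and $c_2T'^{m_2}$ nonreal. Take the scales $\delta=\varepsilon^{m_1}$ and $\delta'=\varepsilon^{m_2}$. By \eqref{Omega}, the covariance of $\G_1$ and $\G_2$ at the corresponding points stays away from zero as $n\to\infty$ and then $\varepsilon\to0$. Let $\varepsilon=\varepsilon_n\to0$ slowly, and pass to a convergent subsequence. By the moment bounds of Lemma \ref{apriori}, the limiting fields have nonzero covariance.
\end{proof}

\section{Locking at double points}\label{sec:lock}

We prove Theorem \ref{lock}. The idea is that, on scales $\delta\gg n^{-1/2}$, the errors in \eqref{loop} are smaller than the contribution $\hbar/\delta$ of a single eigenvalue. The loop equations then hold for individual samples, precisely enough to locate each eigenvalue.

Write $\delta=\delta_n$ and put $y_n=\Re\overline Y_n(x_n+i\delta)$. By Proposition \ref{local}(iii), $y_n\to y_0$. For fixed $N,\eta>0$, let
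\[
\mathcal S_1=\{x\in\C:\ |x-x_n|\le N\delta,\ \operatorname{dist}(x,\operatorname{spec}M_1)\ge\eta\delta\},
\]
and define $\mathcal S_2$ likewise around $y_n$. The symbols $o_P,O_P$ denote estimates in probability. They are uniform on these sets, for every choice of $N,\eta$. Let $\Gamma$ be the circle $|x|=2R_0$, with $R_0$ from Lemma \ref{norm}.

\paragraph{Step 1: first order.}
Let $A_1^0,A_2^0$ be the resolvents at $x_n+i\delta$ and $y_n+i\delta$. On $\mathcal S_j$ we have $|A_j|\le C|A_j^0|$. By \eqref{H} and weak convergence,
\begin{equation}\label{UI}
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\E\tr\big(|A_1^0|^2\,\mathbf 1_{|M_1-x_0|\le\varepsilon}\big)=0 .
\end{equation}
Together with \eqref{slope}, this gives $\wh Y'=V''+\tr A_1^2=a+o_P(1)$ on $\mathcal S_1$.

Moreover $\Im\overline Y_n(x_n+i\delta)=(a+o(1))\delta$. By \eqref{var}, $\wh Y-\overline Y_n=O_P(\hbar/\delta)=o_P(\delta)$ at this point. Hence
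\begin{equation}\label{affine}
\wh Y(x)=y_n+a(x-x_n)+o_P(\delta)\qquad\text{on }\mathcal S_1 .
\end{equation}
By Proposition \ref{local}(iii) and \eqref{var}, $\wh X(y_n+i\delta)\to x_0$ in $L^2$. As $x_0$ is real, $\delta\tr|A_2^0|^2=|\Im\tr A_2^0|\to0$ in $L^2$. So $\wh X=x_0+o_P(1)$ on $\mathcal S_2$.

\paragraph{Step 2: the errors.}
We claim that
\begin{equation}\label{errors}
e_1=o_P(\hbar/\delta)\ \text{ on }\mathcal S_1\times\mathcal S_2,\qquad
e_1,e_2=o_P(\hbar/\delta)\ \text{ on }\Gamma\times\mathcal S_2 .
\end{equation}
Splitting the spectrum of $M_1$ as in \eqref{UI} gives
\[
\tr\big(|A_1^0|^2|A_2^0|^2\big)\le\delta^{-2}\tr\big(|A_1^0|^2\mathbf 1_{|M_1-x_0|\le\varepsilon}\big)+C\varepsilon^{-2}\tr|A_2^0|^2 .
\]
So the left side has mean $o(\delta^{-2})$. It is also at most $\delta^{-2}\tr|A_1^0|^2$. By \eqref{H} and \eqref{var}, $\tr|A_1^0|^2$ is a bounded constant plus a term of $L^2$ norm $O(\hbar/\delta^2)=o(1)$.

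Now apply \eqref{noise}, using Lemma \ref{norm} for the factor $\|M_1\|^{d_1}$. For $x=x_n+\delta\zeta$ and $y=y_n+\delta\zeta'$ with $\zeta,\zeta'$ bounded, we get
\[
\E|e_1|^2\le o(\hbar^2/\delta^2)\,|\Im\zeta\,\Im\zeta'|^{-4}.
\]
For $x$ near $\Gamma$, the same bound holds for $e_1$ and $e_2$ with $\Im x$ in place of $\Im\zeta$. Indeed, $\E(1+\tr|A_2^0|^2)^2=o(\delta^{-2})$ by Step 1.

If $F$ is holomorphic in a bidisc of fixed radius, subharmonicity of $\log|F|$ and Jensen's inequality bound $|F|^2$ at the centre by $C\int|F|^2|\Im\zeta\,\Im\zeta'|^4$. The $e_j$ are holomorphic away from the spectra, so \eqref{errors} follows.

\paragraph{Step 3: a relation between $\wh X$ and $\wh Y$.}
Eliminating $u$ from \eqref{loop} gives
\begin{equation}\label{elim}
(x-\wh X)\Xi_1=(y-\wh Y)\Xi_2+(y-\wh Y)e_2-(x-\wh X)e_1 .
\end{equation}
Let $\wh E(x,y)$ be the polynomial part of $(y-\wh Y)\Xi_2$ at $x=\infty$. It is a polynomial of bounded degree, with leading term $-w_0y^{d_2+1}$ in $y$. Its coefficients are bounded when $\|M_1\|,\|M_2\|\le R_0$.

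We first show that $\wh E=-w_0E_n+O_P(\hbar)$. For fixed nonreal $y$, the argument of Step 2 gives $e_1,e_2=O_P(\hbar)$ on $\Gamma$. Take polynomial parts in \eqref{elim} by Cauchy integrals over $\Gamma$. Since the left side is a polynomial in $x$, we get
\[
(y-\wh Y)\Xi_2=\wh E+O_P(\hbar)\qquad\text{on }\Gamma .
\]
Both sides are polynomials in $y$, so by interpolation we may put $y=\wh Y(x)$. Thus $\wh E(x,\wh Y(x))=O_P(\hbar)$.

By \eqref{var} and Proposition \ref{local}(ii), the polynomial $\wh E+w_0E_n$ is therefore $O_P(\hbar)$ at $(x,\overline Y_n(x))$, for each nonreal $x\in\Gamma$. Its degree in $y$ is at most $d_2$. No nonzero polynomial of this kind vanishes on the graph of $Y$, because $E$ is irreducible. So finitely many such evaluations control all its coefficients, and the claim follows.

Now take polynomial parts in \eqref{elim} for $y\in\mathcal S_2$. By \eqref{errors},
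\[
(x-\wh X(y))\,\Xi_1(x,y)=-w_0E_n(x,y)+e_3(x,y),
\]
where $e_3$ is a polynomial in $x$ with coefficients $o_P(\hbar/\delta)$. Hence $E_n(\wh X,y)=o_P(\hbar/\delta)$ and
\[
\Xi_1(x,y)=-w_0\,\frac{E_n(x,y)-E_n(\wh X,y)}{x-\wh X}+o_P(\hbar/\delta).
\]

Near $(x_0,y_0)$, Weierstrass preparation gives
\[
E_n(x,y)=F_n(x,y)\,\big(x^2-\Sigma_n(y)x+\Theta_n(y)\big).
\]
The functions $F_n,\Sigma_n,\Theta_n$ are holomorphic and converge, and $F_n$ is bounded away from zero. The form of the tangent cone gives $\Sigma_n'(y_0)\to2/a$. It follows that
\[
\Xi_1(x,y)=-w_0F_n(x,y)\big(x+\wh X(y)-\Sigma_n(y)\big)+o_P(\hbar/\delta).
\]
At $y=\wh Y(x)$, the first equation in \eqref{loop} reads $\Xi_1=-e_1$. By \eqref{errors} we arrive at
\begin{equation}\label{key}
x+\wh X(\wh Y(x))-\Sigma_n(\wh Y(x))=o_P(\hbar/\delta),
\end{equation}
uniformly for $x\in\mathcal S_1$ with $\wh Y(x)\in\mathcal S_2$.

\paragraph{Step 4: proof of (b).}
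Take an interval as in (b). Surround it by a rectangle of height $2$ through its endpoints, and map this rectangle to the $x$-plane. By \eqref{affine}, relation \eqref{key} holds along it. Its image under $\wh Y$ winds once around the eigenvalues of $M_2$ belonging to the interval, and around no others.

Let $N_1,N_2$ be the two numbers of points in the interval. Integrate \eqref{key} against $\d\wh Y$. We have
\[
\oint x\,\d\wh Y=-\oint\wh Y\,\d x=2\pi i\hbar N_1,\qquad \oint\wh X\,\d y=-2\pi i\hbar N_2,\qquad\oint\Sigma_n\,\d y=0 .
\]
The contour has length $O(\delta)$. So $N_1-N_2=o_P(1)$, uniformly in the interval. This difference is an integer, which proves (b).

\paragraph{Step 5: proof of (a).}
Let $x=x_n+\delta\zeta$, with $\zeta$ in a compact subset of $\C\setminus\R$. Differentiating \eqref{key} by Cauchy's estimate gives $\wh X'=1/a+o_P(1)$ at the corresponding points $y$.

Put $y=\overline Y_n(x)$, and expand \eqref{key} around $y$ in the small quantity $\wh Y(x)-y=O_P(\hbar/\delta)$. Since $\wh X'-\Sigma_n'=-1/a+o_P(1)$, we get
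\[
\big(\wh X(y)-\E\wh X(y)\big)-\frac1a\big(\wh Y(x)-y\big)=\Sigma_n(y)-x-\E\wh X(y)+o_P(\hbar/\delta).
\]
The left side is centred, with $L^2$ norm $O(\hbar/\delta)$. The deterministic term on the right must therefore be $o(\hbar/\delta)$.

Multiply by $-a\delta/\hbar$. Since $y=y_n+a\delta\zeta+o(\delta)$, and the fields are tight as holomorphic functions, we obtain $\G_2(\zeta)-\G_1(\zeta)=o_P(1)$ locally uniformly. \qed

\appendix

\section{A bound on the norms}

\begin{lemma}\label{norm}
Consider $k\times k$ matrices, $k\le2n$, with the weight in \eqref{model}. There are constants $R_0,R_1,c>0$ such that $\mathbb P(\|M_j\|>t)\le e^{-cnt^2}$ for $t\ge R_0$, and such that $\pi_k,\sigma_k$ have no real zeros outside $[-R_1,R_1]$.
\end{lemma}

\begin{proof}
Let $v$ be the first basis vector, $J=vv^*$ and $T=\|M_1v\|^2+\|M_2v\|^2$. Consider the vector field $\dot M_j=JM_j+M_jJ$. Its divergence is $4k$, and $\dot T\le4T$. The derivative of $\Tr(V(M_1)+W(M_2)-M_1M_2)$ along it is
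\[
2\big(M_1V'(M_1)+M_2W'(M_2)\big)_{11}-4\Re(M_1M_2)_{11}\ge c_0T-C
\]
for some $c_0>0$, because one of the potentials has degree at least four.

Integrate by parts against $e^{\theta nT}$ for small $\theta\ge0$. This gives
\[
(c_0-4\theta)\,\E[Te^{\theta nT}]\le(C+8)\,\E e^{\theta nT}.
\]
Hence $\E e^{\theta nT}\le e^{Cn}$ for some $\theta>0$. By unitary invariance this holds for every unit vector $v$. A $\frac12$-net of the unit sphere with at most $25^k$ points then gives the tail bound.

By Heine's formula, $\pi_k(x)=\E\det(x-M_1)$. For large $x>0$, the event $\|M_1\|\le x/2$ contributes at least $\frac12(x/2)^k$. The determinant can be negative only when $\|M_1\|>x$. That event contributes at most
\[
(x/2)^k\sum_{j\ge1}(4j+4)^ke^{-cnj^2x^2}
\]
in modulus, which is smaller once $x\ge R_1$. The cases of negative $x$ and of $\sigma_k$ are the same.
\end{proof}

\section{Ratios of characteristic polynomials}\label{app:ratio}

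We prove \eqref{ratio}. Put
\[
F(x)=\prod_a\frac{z_a-x}{w_a-x},\qquad \wt F(y)=\prod_d\frac{z_d'-y}{w'_d-y}.
\]
By the Harish-Chandra--Itzykson--Zuber and Andr\'eief formulas, the left side of \eqref{ratio} is
\[
\det[\langle F\pi_j|\wt F\sigma_k\rangle]_{j,k<n}\Big/\prod_{k<n}h_k .
\]

Form a square matrix as follows. Its rows are labelled by the functions $\pi_0,\dots,\pi_{n-1}$, the functions $(w_b-x)^{-1}$, and the points $z'_d$. Its columns are labelled by the functions $\sigma_0,\dots,\sigma_{n-1}$, the points $z_a$, and the functions $(w'_c-y)^{-1}$. The entry is the pairing for two functions, the value for a function and a point, and zero for two points.

The Schur complement of the first $n$ rows and columns is the matrix in \eqref{ratio}. So the determinant of the whole matrix is $\prod h_k$ times the numerator of \eqref{ratio}.

Now $F\pi_j$ is a monic polynomial of degree $j$ plus a combination of the $(w_b-x)^{-1}$. Replacing $\pi_j$ by $F\pi_j$, and likewise $\sigma_k$ by $\wt F\sigma_k$, therefore leaves the determinant unchanged. Afterwards the columns $z_a$ vanish outside the rows $w_b$, and the rows $z_d'$ vanish outside the columns $w_c'$. The determinant thus equals $\det[\langle F\pi_j|\wt F\sigma_k\rangle]$ times the two Cauchy determinants. This proves \eqref{ratio}.

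\end{document}
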